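\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\del}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rot}{rot}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\title{Infinitely many Weinstein structures on a 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact simply connected smooth 4-manifold that carries
infinitely many Weinstein structures, and hence infinitely many Stein
structures, with pairwise non-symplectomorphic completions. They are homotopic
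as almost complex structures and have contactomorphic boundaries, and no two
are deformation equivalent as strong symplectic fillings.

In each of them the neighborhood of one immersed Lagrangian torus accounts for
all of symplectic cohomology, and the degrees of its corners tell the
structures apart. We also show that every Weinstein 4-manifold acquires
infinitely many Weinstein structures after boundary connected sum with a fixed
manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Recall that a \emph{Weinstein domain} is a compact exact symplectic manifold
$(M,d\lambda)$ whose Liouville vector field points out of $M$ and is
gradient-like for a Morse function. Attaching the positive half of the
symplectization of $\del M$ gives its \emph{completion} $\widehat M$. Up to
deformation, Weinstein domains are the same as Stein domains, and deformation
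equivalent domains have symplectomorphic completions \cite{CE}.

In dimension at least six, a manifold that has one Weinstein structure has
infinitely many with pairwise non-symplectomorphic completions, see
\cite{McL,AS} and \cite[Chapter 17]{CE}. The constructions rely on flexibility
that is not available in dimension four, where the known results point towards
finiteness. The structures on $B^4$, $S^1\times B^3$ and $T^2\times D^2$ are
unique up to symplectomorphism of completions \cite{CE,Wen}. On a fixed compact
4-manifold the adjunction inequality allows only finitely many first Chern
classes \cite{LM2}. A fixed 3-manifold has only finitely many strongly fillable
contact structures up to contactomorphism \cite{CGH,Gay}. This leads to the
question whether a compact 4-manifold can carry infinitely many Stein
structures up to diffeomorphism and deformation. As far as we know, no example
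has been found before.

In this paper we give such examples. They are reminiscent of an idea of
Dimitroglou Rizell, Ekholm and Tonkonog \cite{DET}: Floer theory of an immersed
Lagrangian should take values in the wrapped invariants of its Weinstein
neighborhood. These are made of words in Reeb chords at the singularities and
paths in the smooth part. They can remember the ambient manifold; in
\cite[Section 7]{DET} the ring $SH^0(\C^2\setminus\{xy=1\})$ is recovered in
this way from the Whitney sphere. We build Weinstein manifolds that are
governed by one immersed surface in the same sense. The degrees of the words
then become invariants of the ambient structure, and we vary these degrees
without changing the smooth manifold.

\subsection{Exotic Weinstein structures}
We write $SH^*$ for symplectic cohomology with rational coefficients. It has a
canonical $\Z$-grading if the domain is simply connected and $c_1=0$.

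\begin{thm}\label{t:main}
There are 4-dimensional Weinstein domains $X_n$, $n\ge2$, with the following
properties.
\begin{itemize}
\item[$(a)$] They are all diffeomorphic to one smooth manifold
$X\simeq S^2\vee S^2$, and the induced almost complex structures on $X$ are
homotopic, with $c_1=0$.
\item[$(b)$] Their boundaries are all contactomorphic.
\item[$(c)$] $SH^j(X_n)=0$ for $2<j<2n$, and $SH^{2n}(X_n)\ne0$.
\end{itemize}
If $m\ne n$, then $\widehat X_m$ and $\widehat X_n$ are not symplectomorphic,
and $X_m$ and $X_n$ are not deformation equivalent as strong symplectic
fillings. In particular, $X$ carries infinitely many Stein structures up to
diffeomorphism and deformation.
\end{thm}

Theorem \ref{t:main} is proved in Section \ref{ssec:proofs}.

\begin{rmk}
Arbitrarily large \emph{finite} families of Stein structures on one 4-manifold
are obtained by varying rotation numbers, see \cite{LM1}. Contact 3-manifolds
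with infinitely many Stein fillings were found by Smith \cite{Smi} and
Ozbagci--Stipsicz \cite{OS}. Akhmedov--Etnyre--Mark--Smith \cite{AEMS} and
Akbulut--Yasui \cite{AY} found infinite families of homeomorphic fillings. The
members of these infinite families are distinguished by their smooth topology.
In the opposite direction, Casals--Etnyre--Kegel \cite{CEK} constructed
infinitely many Legendrian knots with equivalent Stein traces.
\end{rmk}

\subsection{Immersed surfaces and stabilized handles}
For comparison, consider the Whitney sphere. Its algebra is
$\C[p,q][(1-pq)^{-1}]$, where $p$ and $q$ are the Reeb chords at the double
point \cite{DET}. Kill the fundamental group of its neighborhood by a handle
attached along a stabilized knot. The algebra is unchanged, but $p$ and $q$ now
have canonical degrees $\pm2r$, where $r$ is the rotation number of the knot.
This gives only finite families: increasing $r$ requires further
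stabilizations, and these change the smooth framing.

We use instead the immersed torus
\[
L=S^1\times(\text{figure eight}).
\]
Its neighborhood $U$ has two different symmetries. One is a contactomorphism
$\phi$ of $\del U$ that does not extend over $U$. The other is a diffeomorphism
$\Psi$ of $U$ that is not symplectic. We find a stabilized Legendrian link
$\Lambda\subset\del U$ that kills $\pi_1(U)$ and on which the two agree up to
smooth isotopy. The domain $X_n$ is obtained by attaching handles along
$\phi^n(\Lambda)$. Then $\Psi^n$ identifies the smooth manifolds and $\phi^n$
identifies their contact boundaries, whereas the degrees at the corners of $L$
depend linearly on $n$.

\begin{rmk}
The map $\phi$ is the twist along a pre-Lagrangian torus that underlies
Luttinger surgery, see \cite{EP,Wen}, and $\Psi$ comes from a handle slide in a
3-dimensional handlebody. Adjusting the topology by handles that Floer theory
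does not see is familiar from higher dimensions \cite{AS,BEE,CE}. Gradings were
used to distinguish Legendrian knots by Chekanov \cite{Che}. For computations
of wrapped invariants of other singular Lagrangian surfaces, see
\cite{EtL,KL,Lek}.
\end{rmk}

\subsection{Generalizations}
The fundamental group in Theorem \ref{t:main} can be made arbitrary.

\begin{cor}\label{c:groups}
For any finite connected 2-complex $K$ there is a compact 4-manifold homotopy
equivalent to $K\vee S^2\vee S^2$ that carries infinitely many Weinstein
structures with pairwise non-symplectomorphic completions.
\end{cor}

If we record the homotopy classes of the words rather than their degrees, then
no condition on $c_1$ is needed. We write $\natural$ for boundary connected
sum.

\begin{thm}\label{t:sum}
There is a compact 4-manifold $X'$ with $\pi_1(X')\cong\Z^2$ such that, for
every connected 4-dimensional Weinstein domain $V$, the manifold
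$V\natural X'$ carries infinitely many Weinstein structures with pairwise
non-symplectomorphic completions. They are homotopic as almost complex
structures and have contactomorphic boundaries.
\end{thm}

Both results are proved in Section \ref{ssec:proofs}.

\section{An immersed torus and two twists}

In this section we describe the domain $U$ and construct the maps $\phi$ and
$\Psi$.

\subsection{The Weinstein neighborhood}
Let $(\widehat P,\beta)$ be a completed Weinstein pair of pants whose skeleton
is a figure eight. Choose coordinates $(r,s)\in[\frac12,\infty)\times\R/\Z$ on
each of the three ends so that $\beta=r\,ds$. Let $h$ be a Lyapunov function
that equals $r^2$ on the ends and is less than $\frac14$ elsewhere. Write
$P=\{h\le1\}$ and let $\gamma_0,\gamma_1,\gamma_2$ be its boundary circles,
oriented by $\del_s$.

Let $(t,p)\in\R/\Z\times\R$ be coordinates on $T^*S^1$, and give
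$T^*S^1\times\widehat P$ the Liouville form $p\,dt+\beta$, with Liouville field
$Z$. Define
\[
H=\{(p,x)\in\R\times\widehat P\colon p^2+h(x)\le1\},\qquad
\Sigma=\del H,\qquad U=S^1\times H.
\]
Then $H$ is a handlebody of genus two that retracts onto $P=H\cap\{p=0\}$, and
the $\gamma_i$ are curves on $\Sigma$. The field $Z$ is outward transverse to
$\del U=S^1\times\Sigma$. After a perturbation of the Morse--Bott circles in
the interior, $U$ is a Weinstein domain with completion
$T^*S^1\times\widehat P$. We write $v\in H_1(U)$ for the class of the
$S^1$-factor.

Near $\gamma_0$ we use coordinates $(s,\theta)$ on $\Sigma$, where
$p=\sin\theta$, $r=\cos\theta$ and $|\theta|<\frac\pi3$. In these coordinates
the contact form on $\del U$ is
\begin{equation}\label{eq:alpha}
\alpha=\sin\theta\,dt+\cos\theta\,ds.
\end{equation}

\subsection{Rotation numbers}\label{ssec:rot}
A \emph{grading structure} on a symplectic manifold $M$ is a homotopy class
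$\eta$ of trivializations of $\det_\C TM$. A loop $\ell$ of oriented Lagrangian
planes in $TM$ then has a rotation number $\rot_\eta(\ell)\in\Z$, equal to half
of its Maslov index. Grading structures form an affine space over $H^1(M;\Z)$,
and we normalize the action so that
\begin{equation}\label{eq:change}
\rot_{\eta+u}(\ell)=\rot_\eta(\ell)+u([\ell]),
\end{equation}
where $[\ell]\in H_1(M)$ is the class of the underlying loop.

For an oriented Legendrian knot $K\subset\del M$ we use the planes spanned by
the Liouville field and the tangent vector of $K$. The two stabilizations
change $\rot_\eta(K)$ by $\pm1$. The core of a Weinstein handle attached along
$K$ is a Lagrangian disk with these tangent planes along its boundary.
Therefore $\eta$ extends over the handle if and only if $\rot_\eta(K)=0$.

A grading structure on $\widehat P$ gives one on $U$, by taking the product
with the constant structure on $T^*S^1$. For such $\eta$ we write
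$\rot_\eta(\gamma_i)$ for the rotation number of $\gamma_i$ in $\widehat P$.
View $P$ as an annulus bounded by $\gamma_0$ and $\gamma_2$ with a disk
removed. The rotational vector field of the annulus defines a structure
$\eta_0$ that is given by $\del_s$ on the end containing $\gamma_0$. It
satisfies
\begin{equation}\label{eq:eta0}
\rot_{\eta_0}(\gamma_0)=0,\qquad\rot_{\eta_0}(\gamma_1)=-1,\qquad
\rot_{\eta_0}(\gamma_2)=0.
\end{equation}

\subsection{Curves on the handlebody}

\begin{lem}\label{l:curves}
There are simple closed curves $\gamma',c\subset\Sigma$, with $\gamma'$
disjoint from $\gamma_0\cup c$, such that the following hold.
\begin{itemize}
\item[$(a)$] $\gamma_0\cup\gamma'$ bounds a properly embedded annulus in $H$.
\item[$(b)$] $c$ meets $\gamma_0$ transversely in one point, and $\gamma_0$ and
$c$ freely generate $\pi_1(H)$.
\item[$(c)$] For a suitable orientation, $[c]=[\gamma_2]$ in $H_1(H)$.
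\end{itemize}
\end{lem}

\begin{proof}
Take a properly embedded arc in $P$ from $\gamma_1$ to $\gamma_2$. Its preimage
under the projection $H\to P$ is a disk $D$. The curve $m=\del D$ is disjoint
from $\gamma_0$ and meets $\gamma_2$ once. The classes of $m$ and $\gamma_0$
are independent in $H_1(\Sigma)$, since $m\cdot\gamma_2=\pm1$,
$\gamma_0\cdot\gamma_2=0$ and $[\gamma_0]\ne0$ in $H_1(H)$.

Let $\gamma'$ be a band sum of $\gamma_0$ and $m$ in $\Sigma$, so that
$\gamma_0\cup m\cup\gamma'$ bounds a pair of pants $Q\subset\Sigma$. Pushing
the interior of $Q\cup D$ into the interior of $H$ gives the annulus in $(a)$.

None of the three boundary circles of $Q$ is null-homologous. Hence
$Q'=\Sigma\setminus\mathrm{int}\,Q$ is connected, since otherwise one of its
components would have a single boundary circle. Let $c$ be the union of an arc
in $Q$ from $\gamma_0$ to $m$ and an arc in $Q'$ with the same endpoints. It
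avoids $\gamma'$ and crosses each of $\gamma_0$ and $m$ once. Cutting $H$ along
$D$ leaves a solid torus whose fundamental group is generated by $\gamma_0$,
and $c$ runs once over the 1-handle with co-core $D$. This proves $(b)$.

Both $c$ and $\gamma_2$ cross $D$ once, so we can orient $c$ so that
$[c]-[\gamma_2]$ is a multiple of $[\gamma_0]$ in $H_1(H)$. Applying to $c$ a
power of a Dehn twist supported close to $\gamma_0$ gives $(c)$ and preserves
the other properties.
\end{proof}

\subsection{The contact twist and the smooth twist}
Fix $0<\delta<\frac\pi3$ so that the annulus $\{|\theta|\le\delta\}$ around
$\gamma_0$ avoids $\gamma'$. Let $\kappa$ be an odd function supported in
$(-\delta,\delta)$ with $\int\kappa(\theta)\sin\theta\,d\theta=\pm1$, and put
\[
f(\theta)=\int_{-\delta}^\theta\kappa(y)\sin y\,dy,\qquad
g(\theta)=-\int_{-\delta}^\theta\kappa(y)\cos y\,dy.
\]
Then $g$ vanishes near $\pm\delta$, while $f$ goes from $0$ to $\pm1$. Thus
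$\tau(s,\theta)=(s+f(\theta),\theta)$ is a Dehn twist of $\Sigma$ along
$\gamma_0$. We choose the sign of $\kappa$ so that
\begin{equation}\label{eq:tau}
\tau_*[c]=[c]+[\gamma_0].
\end{equation}
Define $\phi\colon\del U\to\del U$ by
\[
\phi(t,s,\theta)=(t+g(\theta),\,s+f(\theta),\,\theta),\qquad|\theta|\le\delta,
\]
and by the identity elsewhere.

\begin{lem}\label{l:contact}
The map $\phi$ is a contactomorphism that is smoothly isotopic to
$\id\times\tau$. For every Legendrian knot $K\subset\del U$ we have
$\rot_{\eta_0}(\phi(K))=\rot_{\eta_0}(K)$.
\end{lem}

\begin{proof}
By \eqref{eq:alpha},
$\phi^*\alpha=\alpha+(g'\sin\theta+f'\cos\theta)\,d\theta=\alpha$. Scaling $g$
to zero gives the smooth isotopy.

Over $\{|\theta|\le\delta\}$ the contact planes have the frame $\del_\theta$,
$e=\sin\theta\,\del_s-\cos\theta\,\del_t$. This frame represents $\eta_0$,
because $Z$ and $\del_\theta$ span the constant Lagrangian plane
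$\langle\del_p,\del_r\rangle$. We have $d\phi(e)=e$ and
$d\phi(\del_\theta)=\del_\theta+\kappa e$. Hence, in the trivialization
$\eta_0$, the tangent vectors of $\phi(K)$ and of $K$ differ by a shear of size
$\kappa$. Scaling $\kappa$ to zero shows that they have the same winding
number.
\end{proof}

\begin{lem}\label{l:smooth}
For any neighborhood $N\subset\Sigma$ of $\gamma'$ there is an orientation
preserving diffeomorphism $\Psi$ of $U$ such that $\Psi^n=\id\times\tau^n$ on
$S^1\times(\Sigma\setminus N)$ for all $n$.
\end{lem}

\begin{proof}
Choose a tubular neighborhood $\R/\Z\times[0,1]\times(-\delta,\delta)$ of the
annulus in Lemma \ref{l:curves}$(a)$, with coordinates $(s,y,\theta)$. We can
arrange that it extends the coordinates around $\gamma_0$ at $y=0$, and that
its other end $\{y=1\}$ lies in $N$. Define $\psi\colon H\to H$ by
$\psi(s,y,\theta)=(s+f(\theta),y,\theta)$ in this neighborhood and by the
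identity elsewhere. Then $\Psi=\id\times\psi$ is as required.
\end{proof}

\section{Handle attachments}

In this section we define the domains $X_n$ and establish those of their
properties that do not involve holomorphic curves.

\subsection{The attaching links}
Pick a point $z\in\Sigma\setminus(\gamma_0\cup c\cup\gamma')$. The three
oriented curves
\[
\{\tfrac13\}\times\gamma_0,\qquad S^1\times\{z\},\qquad\{\tfrac23\}\times c
\]
in $\del U$ are pairwise disjoint and avoid the torus $S^1\times\gamma'$. Make
them Legendrian by a $C^0$-small isotopy. Then stabilize each of them at least
once, so that the resulting knots $A$, $B$ and $C$ satisfy
\begin{equation}\label{eq:rots}
\rot_{\eta_0}(A)=-1,\qquad\rot_{\eta_0}(B)=\rot_{\eta_0}(C)=0.
\end{equation}
All of this can be done in the complement of $S^1\times\gamma'$. Write
$\Lambda=A\cup B\cup C$.

For $n\ge0$, let $X_n$ be the result of attaching Weinstein 2-handles to $U$
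along $\phi^n(\Lambda)$. Let $X_n'$ be the result of attaching only the handle
along $\phi^n(C)$. By \eqref{eq:tau} and Lemmas \ref{l:curves} and
\ref{l:contact}, the attaching circles represent the classes
\begin{equation}\label{eq:classes}
[\phi^n(A)]=[\gamma_0],\qquad[\phi^n(B)]=v,\qquad
[\phi^n(C)]=[\gamma_2]+n[\gamma_0],
\end{equation}
which form a basis of $H_1(U)$.

\begin{prp}\label{p:diffeo}
For every $n$ there is an orientation preserving diffeomorphism $X_0\to X_n$
and a contactomorphism $\del X_0\to\del X_n$. The same holds for $X_0'$ and
$X_n'$. The manifold $X_0$ is homotopy equivalent to $S^2\vee S^2$ and has zero
intersection form, and $\pi_1(X_0')\cong\Z^2$.
\end{prp}

\begin{proof}
The contactomorphism $\phi^n$ takes $\Lambda$ to $\phi^n(\Lambda)$, so it
induces a contactomorphism of the Legendrian surgeries.

Give $\Lambda$ its surgery framing, which is the contact framing minus one.
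Then $\phi^n$ takes it to the surgery framing of $\phi^n(\Lambda)$. Apply Lemma
\ref{l:smooth} with $N$ so small that $S^1\times\overline N$ avoids $\Lambda$.
Then $\Psi^n$ agrees with $\id\times\tau^n$ on a neighborhood of $\Lambda$ in
$\del U$, and $\id\times\tau^n$ is isotopic to $\phi^n$. Thus the framed links
$\Psi^n(\Lambda)$ and $\phi^n(\Lambda)$ are smoothly isotopic, and after an
isotopy $\Psi^n$ extends to a diffeomorphism $X_0\to X_n$. Both arguments apply
to $C$ in place of $\Lambda$.

By Lemma \ref{l:curves}$(b)$, $\pi_1(U)$ is the product of $\langle v\rangle$
and the free group on $\gamma_0$ and $c$. Hence $\pi_1(X_0')\cong\Z^2$ and
$\pi_1(X_0)=1$. Since the classes \eqref{eq:classes} are independent,
$H_2(X_0)=H_2(U)\cong\Z^2$. This group is generated by the tori
$S^1\times\gamma_i$, which lie in $\del U$, so the intersection form vanishes.
Finally, a simply connected 2-complex is homotopy equivalent to a wedge of
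2-spheres.
\end{proof}

\subsection{Grading structures}

\begin{lem}\label{l:grading}
There is a grading structure $\eta_n$ on $\widehat P$ such that the induced
structure on $U$ extends over $X_n$, and
\[
\rot_{\eta_n}(\gamma_0)=1,\qquad\rot_{\eta_n}(\gamma_1)=n-2,\qquad
\rot_{\eta_n}(\gamma_2)=-n.
\]
In particular $X_n$ and $X_n'$ have $c_1=0$, and the diffeomorphisms of
Proposition \ref{p:diffeo} preserve the almost complex structures up to
homotopy.
\end{lem}

\begin{proof}
Let $u_n\in H^1(P;\Z)$ take the values $1$, $n-1$ and $-n$ on $\gamma_0$,
$\gamma_1$ and $\gamma_2$; such a class exists because the values sum to zero.
Its pull-back to $U$ vanishes on $v$, and so it takes the values $1,0,0$ on the
classes \eqref{eq:classes}. Put $\eta_n=\eta_0+u_n$. By \eqref{eq:change},
\eqref{eq:rots} and Lemma \ref{l:contact}, every component of $\phi^n(\Lambda)$
has rotation number zero with respect to $\eta_n$. Therefore $\eta_n$ extends
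over the handles. The rotation numbers of the $\gamma_i$ follow from
\eqref{eq:eta0}.

For the last statement, $X_n$ and $X_n'$ have the homotopy type of 2-complexes.
Two almost complex structures inducing the same orientation are then homotopic
if their difference class in $H^2$ vanishes. Twice this class is the difference
of the first Chern classes, and $H^2$ is torsion-free because $H_1$ is.
\end{proof}

\subsection{Deformations of strong fillings}
A \emph{strong filling} is a compact symplectic manifold with an outward
Liouville field defined near its boundary. Two strong fillings are
\emph{deformation equivalent} if, after a diffeomorphism, they are joined by a
smooth family of such structures. The Liouville fields in the family need not
extend to the interior, but the completions are still defined.

\begin{lem}\label{l:moser}
Let $M$ be a compact 4-manifold with zero intersection form, and let
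$\omega_\sigma$, $0\le\sigma\le1$, be a smooth family of strong filling
structures on $M$. Then the completions of $(M,\omega_0)$ and $(M,\omega_1)$
are symplectomorphic.
\end{lem}

\begin{proof}
The class $[\omega_\sigma]$ vanishes on $\del M$, so it lies in the image of
$H^2(M,\del M;\R)\to H^2(M;\R)$. This map is given by the intersection form,
and hence $\omega_\sigma$ is exact.

Identify the completions with a fixed manifold
$M\cup([0,\infty)\times\del M)$ so that
$\omega_\sigma=d(e^\rho\alpha_\sigma)$ on the end, where $\alpha_\sigma$ is a
smooth family of contact forms. Choose global primitives $\lambda_\sigma$
depending smoothly on $\sigma$. On the end,
$\lambda_\sigma-e^\rho\alpha_\sigma$ is closed. After subtracting exact forms
we may therefore assume that
\[
\lambda_\sigma=e^\rho\alpha_\sigma+a_\sigma\quad\text{for }\rho\ge1,
\]
where $a_\sigma$ is a closed 1-form pulled back from $\del M$. Define
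$W_\sigma$ by $\iota_{W_\sigma}\omega_\sigma=-\del_\sigma\lambda_\sigma$. Since
$\omega_\sigma=e^\rho(d\rho\wedge\alpha_\sigma+d\alpha_\sigma)$, for $\rho\ge1$
we have $W_\sigma=W'_\sigma+e^{-\rho}W''_\sigma$ with $W_\sigma'$ and
$W_\sigma''$ independent of $\rho$. Thus $W_\sigma$ is bounded in a cylindrical
metric. Its flow exists up to time one and pulls $\omega_1$ back to $\omega_0$.
\end{proof}

\section{Symplectic cohomology}

In this section we show that the neighborhood of $L$ carries all of the
symplectic cohomology of $X_n$, compute it, and prove the results stated in the
introduction.

\subsection{Background}
The symplectic cohomology of a Liouville domain $M$ is a direct sum over free
homotopy classes of loops in $M$, and we always include all classes. A grading
structure gives it a $\Z$-grading, and on the summand of contractible loops
this grading is independent of the choice. We use the conventions of
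\cite{Sei}, in which the map $H^*(M)\to SH^*(M)$ has degree zero. We need the
following known results.
\begin{itemize}
\item[(S1)] A symplectomorphism $\widehat M\to\widehat M'$ between completions
of Liouville domains is diffeotopic to an exact one. It induces an isomorphism
of symplectic cohomology that respects free homotopy classes and the grading of
the contractible summand. See \cite[Lemma 11.2 and Section 17.1]{CE} and
\cite{BEE,Sei}.
\item[(S2)] $SH^*(\widehat M\times\widehat M')\cong
SH^*(\widehat M)\otimes SH^*(\widehat M')$ for the product grading structure
\cite{Oan,Sei}.
\item[(S3)] Attaching a subcritical handle does not change symplectic
cohomology \cite{Cie}. In particular
$SH^*(M\natural M')\cong SH^*(M)\oplus SH^*(M')$, and $SH^*$ vanishes for
subcritical domains.
\item[(S4)] Let $M$ be obtained from a Liouville domain $M_0$ by attaching
critical handles along a Legendrian link $\Lambda$, and fix a grading structure
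on $M$. Then there is an exact triangle consisting of a degree zero map
$SH^*(M)\to SH^*(M_0)$ and, as third term, the Hochschild homology of the
Chekanov--Eliashberg dg-algebra $CE(\Lambda)$ \cite[Section 5]{BEE}.
\end{itemize}
The maps in (S2)--(S4) are defined by counting curves that provide homotopies
between their asymptotic loops. They therefore respect free homotopy classes in
the ambient manifold.

Recall that $CE(\Lambda)$ is generated by Reeb chords, over the semi-simple
ring with one idempotent $e_K$ for each component $K$ of $\Lambda$. The next
consequence of (S4) is well known, and we include the argument.

\begin{lem}\label{l:stabilized}
In the situation of {\rm(S4)}, assume that $\dim M=4$ and that $\Lambda$ is
obtained from a Legendrian link by stabilizing every component. Then
$SH^*(M)\to SH^*(M_0)$ is an isomorphism.
\end{lem}

\begin{proof}
Perform the stabilization of each component $K$ in a Darboux ball for the
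contact form, by adding to its Lagrangian projection a loop of area $\epsilon$.
This creates a Reeb chord $a_K$ of action $\epsilon$. All other chords, and all
closed Reeb orbits, have action bounded away from zero as $\epsilon\to0$. For
small $\epsilon$, a disk contributing to $\del a_K$ therefore has no negative
punctures. By monotonicity it stays over the Darboux ball, where the only such
disk is the lift of the region enclosed by the loop. Hence $\del a_K=\pm e_K$,
compare \cite{Che}. It follows that the unit $\sum_Ke_K$ is a boundary. Thus
$CE(\Lambda)$ is quasi-isomorphic to the zero algebra, and its Hochschild
homology vanishes.
\end{proof}

\begin{rmk}
In terms of wrapped Fukaya categories, the co-cores of the new handles are zero
objects by \cite{EkL}. The categories of $M$ and $M_0$ are then derived
equivalent by \cite{GPS}, and their Hochschild homology is symplectic
cohomology by \cite{CDGG}.
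\end{rmk}

\subsection{The neighborhood of the immersed torus}
Each $\gamma_i$ follows arcs of the figure eight and turns a corner whenever it
reaches the double point. The non-constant orbits below are thus cyclic words
in corners and paths on $L$, as in \cite{DET}. Since the singularity is a
product, we can compute them one factor at a time.

\begin{lem}\label{l:SHU}
Give $U$ the grading structure induced by a structure $\eta$ on $\widehat P$,
and write $r_i=\rot_\eta(\gamma_i)$. The free homotopy classes in which
$SH^*(U)$ is non-zero are
\[
v^a\quad\text{and}\quad v^a\gamma_i^k,\qquad a\in\Z,\quad k\ge1,\quad i=0,1,2.
\]
In the class $v^a$ it is non-zero exactly in degrees $0,1,2$. In the class
$v^a\gamma_i^k$ it is non-zero exactly in degrees $-2kr_i$, $-2kr_i+1$ and
$-2kr_i+2$.
\end{lem}

\begin{proof}
Use a Hamiltonian on $\widehat P$ that is $C^2$-small on $P$ and is a strictly
convex function of $r$ with unbounded slope on the ends. Besides the constant
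orbits, it has one Morse--Bott circle of orbits in each class $\gamma_i^k$,
$k\ge1$. These classes are non-trivial and pairwise distinct, already in
$H_1(P)$. There are hence no differentials between different circles, or
between a circle and the constant orbits.

The constant orbits contribute $H^*(P)$, which is non-zero in degrees $0$ and
$1$. In the trivialization $\del_s$ each circle contributes $H^*(S^1)$ in
degrees $0$ and $1$, exactly as in $T^*S^1$. Passing to the trivialization
$\eta$ changes the Conley--Zehnder index by $2kr_i$, and moves these two
generators to degrees $-2kr_i$ and $-2kr_i+1$. (As a check on the sign, for
$\C$ the rotation number is $1$, and the unit is killed by a generator of
degree $-1$.)

With its constant grading structure, $T^*S^1$ has symplectic cohomology
$H^*(S^1)$ in every class $v^a$. The lemma follows from (S2).
\end{proof}

\subsection{Proofs of the main results}\label{ssec:proofs}

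\begin{proof}[Proof of Theorem \ref{t:main}]
Take $X=X_0$. Properties $(a)$ and $(b)$ follow from Proposition \ref{p:diffeo}
and Lemma \ref{l:grading}.

Since $\phi^n$ is a contactomorphism, $\phi^n(\Lambda)$ is obtained from a
Legendrian link by stabilizing every component. By Lemmas \ref{l:grading} and
\ref{l:stabilized}, $SH^*(X_n)$ is isomorphic to $SH^*(U)$ graded by $\eta_n$.
Here $(r_0,r_1,r_2)=(1,n-2,-n)$. For $n\ge2$ we have $r_0,r_1\ge0$, so by Lemma
\ref{l:SHU} the classes $v^a$, $v^a\gamma_0^k$ and $v^a\gamma_1^k$ contribute
only in degrees $\le2$. The degrees $j>2$ with $SH^j(X_n)\ne0$ are therefore
exactly
\[
2kn,\quad2kn+1,\quad2kn+2,\qquad k\ge1.
\]
This proves $(c)$.

As $X_n$ is simply connected, (S1) shows that the graded vector space
$SH^*(X_n)$ is an invariant of the symplectic manifold $\widehat X_n$. By $(c)$
it determines $n$. Finally, $X$ has zero intersection form, so by Lemma
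\ref{l:moser} a deformation equivalence between the strong fillings $X_m$ and
$X_n$ would give a symplectomorphism $\widehat X_m\to\widehat X_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:groups}]
We may assume that $K$ has a single vertex. Attach to $B^4$ one Weinstein
1-handle for each edge of $K$, and choose a grading structure. Represent the
attaching maps of the 2-cells by a Legendrian link. Stabilize every component
at least once, so that all rotation numbers become zero. Attaching handles
gives a Weinstein domain $V\simeq K$ with $c_1=0$, and $SH^*(V)=0$ by (S3) and
Lemma \ref{l:stabilized}.

The domains $V\natural X_n$ are diffeomorphic, and
$SH^*(V\natural X_n)\cong SH^*(X_n)$ lies in the summand of contractible loops.
By (S1) and Theorem \ref{t:main}$(c)$ their completions are pairwise
non-symplectomorphic for $n\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sum}]
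Take $X'=X_0'$ and put $M_n=V\natural X_n'$, $n\ge1$. By Proposition
\ref{p:diffeo} and Lemma \ref{l:grading}, the $M_n$ are diffeomorphic to
$V\natural X'$, with homotopic almost complex structures and contactomorphic
boundaries.

Let $M$ be any connected Weinstein domain and let $G\cong\Z^2$ be a free factor
of $\pi_1(M)$. Write $S(G)$ for the set of non-trivial elements of $G$ in whose
free homotopy class $SH^*(M)$ is non-zero. By the theorems of Grushko and
Kurosh, a finitely generated group has only finitely many conjugacy classes of
such free factors. The isomorphism types of the pairs $(G,S(G))$ therefore form
a finite set $\mathcal S(M)$. By (S1), this set depends only on the symplectic
manifold $\widehat M$.

Consider the free factor $G_n=\pi_1(X_n')$ of $\pi_1(M_n)$. We identify it with
$\Z^2$ by the basis $v,\gamma_0$. By \eqref{eq:classes} and the relation
$\sum_i[\gamma_i]=0$, in $G_n$ we have
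\[
\gamma_0=(0,1),\qquad\gamma_1=(0,n-1),\qquad\gamma_2=(0,-n).
\]
Distinct elements of $G_n$ are not conjugate in $\pi_1(M_n)$, and non-trivial
ones are not conjugate into $\pi_1(V)$. Hence (S3) and Lemmas
\ref{l:stabilized} and \ref{l:SHU} give
\[
S(G_n)=\{(a,b)\in\Z^2\setminus\{0\}\colon b\ge0\ \text{ or }\ n\mid b\}.
\]
This set has asymptotic density $\frac12(1+\frac1n)$ in the dilates of any
ellipse centered at the origin. Thus no two of the pairs $(G_n,S(G_n))$ are
isomorphic.

If $\widehat M_m$ is symplectomorphic to $\widehat M_n$, then $(G_m,S(G_m))$
belongs to the finite set $\mathcal S(M_n)$. Each symplectomorphism class
therefore contains only finitely many of the $\widehat M_n$, and the theorem
follows.
\end{proof}

\section{Outlook}

Our examples have $b_2=2$. Their boundary $Y$ has $H^1(Y)\ne0$, which allows
different fillings to grade the Reeb orbits of $Y$ differently. This mechanism
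is not available when $Y$ is a homology sphere.

\begin{que}
Is there a compact contractible 4-manifold with infinitely many Stein
structures up to diffeomorphism and deformation?
\end{que}

The contactomorphisms in Theorem \ref{t:main}$(b)$ are not the restrictions of
the diffeomorphisms in $(a)$. The two differ by a power of a twist along the
torus $S^1\times\gamma'$, which survives in $Y$. For this reason, gluing a
fixed concave cap to the $X_n$ need not give diffeomorphic closed manifolds.
Our results do not address the corresponding finiteness question for closed
symplectic 4-manifolds, nor the following relative version of it.

\begin{que}
Can a compact 4-manifold carry infinitely many Weinstein structures that induce
isotopic contact structures on the boundary and have pairwise
non-symplectomorphic completions?
\end{que}

\end{document}
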